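\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}

\title{The High-Accuracy Oracle Complexity of Fixed-Point Equations:\\ Arbitrary Norms and Gradual Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Halpern iteration finds an $\epsilon$-approximate fixed point of a nonexpansive operator on a convex set of diameter $D$ with $\cO(D/\epsilon)$ queries, whatever the norm. Bounds polynomial in the dimension $d$ and in $\ln(D/\epsilon)$ have so far required special norms, chiefly $\ell_p$. We show that $\cO(d^2\ln(D/\epsilon))$ queries suffice in \emph{every} $d$-dimensional normed space, answering a question of Haslebacher, Lill, Schnider, and Weber. The same number of queries reaches Goebel's minimal displacement bound, up to $\epsilon$, for every Lipschitz operator, and the method extends to Busemann spaces. It also applies to operators that contract only toward their fixed point, for which we prove that the factor $d^2$ is optimal up to $\ln d$ among deterministic algorithms. We then turn to the gradually expansive operators of Diakonikolas, for which the known bound is $\cO(D/\epsilon)$. We prove that their oracle complexity is
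\[
\exp\Big(\Theta\big(\sqrt{\ln d\cdot\ln(D/\epsilon)}\big)\Big)\qquad\text{for}\quad \ln^2(D/\epsilon)\le d\le D/\epsilon .
\]
The upper bound is deterministic and holds in every norm, while the lower bound holds in $\ell_\infty$ against randomized algorithms. Thus, at high accuracy, this class lies strictly between nonexpansive and general Lipschitz operators. All our bounds count queries; the algorithms are not time-efficient.
\end{abstract}

\section{Introduction}

Let $(\cE,\|\cdot\|)$ be a real normed space of dimension $d$, let $\cC\subset\cE$ be a nonempty compact convex set of diameter at most $D$, and let $T:\cC\to\cC$. We call $r(x):=\|T(x)-x\|$ the residual of $x$, and say that $x$ is an $\epsilon$-approximate fixed point if $r(x)\le\epsilon$. An algorithm knows $\cC$ and the norm, and learns about $T$ only by evaluating it. Its cost is the number of evaluations, or queries.

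Two theories address this problem when $T$ is nonexpansive (1-Lipschitz). The first is dimension-free. Halpern iteration \cite{Hal67} needs $\cO(D/\epsilon)$ queries in any norm \cite{SS17,CC23}, and this is optimal in high dimensions \cite{PR22}. Diakonikolas \cite{Dia25} recently extended this theory beyond Lipschitz constant one. She treated mildly expansive operators, whose Lipschitz constant is below $1+\epsilon/D$, and introduced \emph{$\alpha$-gradually expansive} operators, defined for $\alpha\in[0,1)$ by
\begin{equation}\label{eq:grad}
\|T(x)-T(y)\|\le\Big(1+\frac{\alpha\max\{r(x),r(y)\}}{D}\Big)\|x-y\|\qquad\text{for all }x,y\in\cC .
\end{equation}
For $\alpha\le0.4$, she showed that $\cO(D/\epsilon)$ queries still suffice.

The second theory accepts a polynomial dependence on $d$ in return for a logarithmic dependence on $1/\epsilon$. This is the regime that matters in applications such as stochastic games, where $\epsilon$ is exponentially small. It has been developed one family of norms at a time: first $\ell_2$ \cite{STW93,HKS99}, then $\ell_\infty$ \cite{CLY25}, and then all $\ell_p$ \cite{HLSW26}. The last of these works asks whether it extends to all norms. Whether it extends to gradually expansive operators has also been open. This leads to the question:
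\begin{center}
\emph{How much of the dimension-free theory has a counterpart at high accuracy?}
\end{center}
We show that the norm is never an obstacle, whereas gradual expansion is, and we determine the size of that obstacle.

\subsection{Contributions and Paper Overview}

Throughout the paper, $L:=\ln(D/\epsilon)$.

\paragraph{Linear convergence in every norm}
For every norm and every nonexpansive operator, $\cO(d^2L)$ queries suffice to find an $\epsilon$-approximate fixed point (Theorem~\ref{thm:norm}). The hidden constant is absolute. For a $\gamma$-Lipschitz operator with $\gamma>1$, the same number of queries gives residual $(1-1/\gamma)D+\epsilon$, where $(1-1/\gamma)D$ is the minimal displacement bound of Goebel \cite{Goe73}. The result extends to compact Busemann spaces of finite dimension (Theorem~\ref{thm:busemann}). The proof is short. It rests on the observation that a classical theorem on supermajority voting \cite{Gre79} can replace the norm-specific centerpoint theorems of earlier work.

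\paragraph{The quadratic dependence on the dimension}
Our algorithm, like its predecessors, uses only the fact that a contraction moves each point closer to the fixed point. For operators with just this property, we prove a deterministic lower bound of $\Omega(d^2L/\ln d)$ queries in an explicit polyhedral norm (Theorem~\ref{thm:quasi}). Hence the linear dependence on $d$ known for $\ell_2$ and $\ell_\infty$ cannot be obtained in general norms from this property alone.

\paragraph{The complexity of gradual expansion}
For each fixed $\alpha<1$ and in every norm, gradually expansive problems can be solved with $\exp(\cO(\sqrt{L\ln(dL)}+\ln(dL)))$ queries (Theorem~\ref{thm:upper}). This replaces $D/\epsilon$ by $(D/\epsilon)^{o(1)}$ whenever $d=(D/\epsilon)^{o(1)}$. We prove a matching lower bound in $\ell_\infty$ for each fixed $\alpha>0$ (Theorem~\ref{thm:lower}). Together they show that the oracle complexity is $\exp(\Theta(\sqrt{L\ln d}))$ for $L^2\le d\le e^L$ (Corollary~\ref{cor:tight}).

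For example, in $\ell_\infty$ with $d=L^2$, the logarithm of the oracle complexity is $\cO(\ln L)$ for nonexpansive operators, $\Theta(\sqrt{L\ln L})$ for gradually expansive ones, and $\Theta(L^3)$ for general Lipschitz ones \cite{HPV89}. The first two classes have the same dimension-free rate, but they are far apart at high accuracy.

\subsection{Further Notes on Related Work}

The closest predecessors of Theorem~\ref{thm:norm} are the $\cO(dL)$ bounds for $\ell_2$ \cite{HKS99} and $\ell_\infty$ \cite{CLY25}, and the bound quadratic in $d$ for $\ell_p$-contractions of the cube \cite{HLSW26}. We borrow their strategy of querying a point at which every possible answer rules out many candidate solutions. Lemma~\ref{lem:vote} is a special case of Greenberg's theorem \cite{Gre79}; we include a proof because we later adapt it. Centerpoints on Hadamard manifolds were used for convex minimization in \cite{Rus18}. Bravo, Cominetti, and Lee \cite{BCL26} approach Goebel's bound by a dimension-free Halpern scheme, at a sublinear rate.

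For some norms, polynomial \emph{running time} is now known: for $\ell_p$ with even $p$ \cite{DFZ26}, for unknown Mahalanobis norms \cite{ADF26}, and for $\ell_\infty$ \cite{Ope26,Fea26}. These results are stronger than Theorem~\ref{thm:norm} in that they control computation, but they rely on the structure of the particular norm. Theorem~\ref{thm:lower} shows that the $\ell_\infty$ result cannot be extended to gradually expansive operators in the oracle model.

The link between fixed-step Halpern iteration and resolvents is discussed in \cite{Dia25}, and the resolvent identity we use is classical \cite{CL71}. Our hard instances in Section~\ref{sec:lower} draw on two known ideas. The first is a chain of hidden signs, as in the $\ell_\infty$ lower bound for nonexpansive operators in \cite{DGM26}. The second is nesting, in which a variable gives useful information only after a subproblem is solved, as in one-permutation discrete contraction \cite{FGMS20}. The work lies in making such nesting continuous and compatible with \eqref{eq:grad}.

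\section{Linear Convergence in Arbitrary Norms}\label{sec:norms}

\subsection{The Elimination Algorithm}

We regard candidate fixed points as voters, each of whom prefers points closer to itself. For a finite set $W$, let
\[
W(y,x):=\{w\in W:\|y-w\|<\|x-w\|\}
\]
be the set of voters who strictly prefer $y$ to $x$.

\begin{lemma}[Greenberg \cite{Gre79}]\label{lem:vote}
For every finite nonempty $W\subset\cC$, there is $x\in\cC$ such that $|W(y,x)|\le\frac{d}{d+1}|W|$ for all $y\in\cC$.
\end{lemma}
\begin{proof}
Suppose not. Then the relatively open sets $U_y:=\{x\in\cC:|W(y,x)|>\frac{d}{d+1}|W|\}$ cover $\cC$. Take a finite subcover $U_{y_1},\dots,U_{y_N}$ and a continuous partition of unity $\varphi_1,\dots,\varphi_N$ subordinate to it. By Brouwer's theorem, some $x\in\cC$ satisfies $x=\sum_i\varphi_i(x)y_i$. By Carath\'eodory's theorem, $x$ is a convex combination of points $y_i$, $i\in I$, where $|I|\le d+1$ and $x\in U_{y_i}$ for all $i\in I$.

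Each set $W(y_i,x)$ with $i\in I$ omits fewer than $|W|/(d+1)$ voters, so some $w$ lies in all of them. Convexity of the norm gives $\|x-w\|\le\max_{i\in I}\|y_i-w\|<\|x-w\|$, a contradiction.
\end{proof}

Algorithm~\ref{alg:elim} repeatedly queries such a point. We analyze it for an operator $S$ that contracts only toward one point, only locally, and only up to an additive error. Section~\ref{sec:upper} needs all three relaxations.

\begin{algorithm}[ht]
\caption{$\textsc{Eliminate}(S,c,s,\gamma,\epsilon)$}\label{alg:elim}
\begin{algorithmic}[1]
\State $h\gets(1-\gamma)\epsilon/8$
\State $W\gets$ a maximal subset of $\{w\in\cC:\|w-c\|\le s\}$ with pairwise distances greater than $h$
\Loop
\State Choose $x\in\cC$ as in Lemma~\ref{lem:vote} and query $S(x)$
\State \textbf{if} $\|S(x)-x\|\le\epsilon$ \textbf{then return} $x$
\State $W\gets W(S(x),x)$
\EndLoop
\end{algorithmic}
\end{algorithm}

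\begin{proposition}\label{prop:elim}
Let $\gamma\in[0,1)$, $s,\epsilon>0$, and $h=(1-\gamma)\epsilon/8$. Let $c,z\in\cC$ satisfy $\|z-c\|\le s$. Suppose that, for all $x\in\cC$ with $\|x-c\|\le2s$,
\begin{equation}\label{eq:quasi}
S(x)\in\cC\qquad\text{and}\qquad\|S(x)-z\|\le\gamma\|x-z\|+h .
\end{equation}
Then Algorithm~\ref{alg:elim} queries only such points and halts after at most $1+d(d+1)\ln(1+2s/h)$ queries. Its output satisfies $\|S(x)-x\|\le\epsilon$ and $\|x-z\|\le2\epsilon/(1-\gamma)$.
\end{proposition}
\begin{proof}
Let $W_0$ be the initial set of voters. By maximality, it contains a voter $w_*$ with $\|w_*-z\|\le h$. The balls of radius $h/2$ around the voters are disjoint and lie in a ball of radius $s+h/2$, so $|W_0|\le(1+2s/h)^d$.

Consider an iteration that starts with $w_*\in W$. If $\|x-c\|>2s$, every voter would strictly prefer $c$ to $x$, contrary to the choice of $x$. Thus \eqref{eq:quasi} applies. If the algorithm does not halt, then $\epsilon<\|S(x)-x\|\le2\|x-z\|+h$. Hence $\|x-z\|>7\epsilon/16$ and $(1-\gamma)\|x-z\|>3h$. It follows that
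\[
\|S(x)-w_*\|\le\gamma\|x-z\|+2h<\|x-z\|-h\le\|x-w_*\| ,
\]
so $w_*$ is never removed. Each nonfinal iteration multiplies $|W|$ by at most $\frac d{d+1}\le e^{-1/(d+1)}$, so there are at most $(d+1)\ln|W_0|$ of them. Finally, the output satisfies $\|x-z\|\le\epsilon+\gamma\|x-z\|+h$, which gives the last claim.
\end{proof}

\subsection{Convergence for Nonexpansive and Mildly Expansive Operators}

\begin{theorem}\label{thm:norm}
Let $\|\cdot\|$ be any norm, let $T:\cC\to\cC$ be $\gamma$-Lipschitz for a given $\gamma\ge1$, and let $\epsilon\in(0,D]$. A deterministic algorithm finds $x\in\cC$ with $r(x)\le(1-1/\gamma)D+\epsilon$ using at most
\[
1+d(d+1)\ln\big(1+64D^2/\epsilon^2\big)
\]
queries to $T$.
\end{theorem}
\begin{proof}
Fix $x_0\in\cC$. Let $\gamma':=1-\frac{\epsilon}{2D}$ and $\lambda:=1-\gamma'/\gamma$. The map $S(x):=\lambda x_0+(1-\lambda)T(x)$ is a $\gamma'$-contraction of $\cC$, so it satisfies \eqref{eq:quasi} with factor $\gamma'$ and with $z$ its fixed point. Run $\textsc{Eliminate}(S,x_0,D,\gamma',\epsilon/2)$, for which $h=\epsilon^2/(32D)$. Proposition~\ref{prop:elim} gives the query bound, and the output satisfies
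\[
r(x)\le\|S(x)-x\|+\lambda\|x_0-T(x)\|\le\epsilon/2+\lambda D\le(1-1/\gamma)D+\epsilon .\qedhere
\]
\end{proof}

The case $\gamma=1$ covers all nonexpansive and contractive operators. For mildly expansive operators, with $\gamma\le1+\epsilon/D$, the residual is at most $2\epsilon$. The map $S$ is the one iterated by the fixed-step Halpern method of \cite{Dia25}; we locate its fixed point by elimination instead.

\subsection{Extension to Geodesic Metric Spaces}

Let $(\cG,\dist)$ be a compact Busemann space \cite{Bac14}. Write $\lambda x\oplus(1-\lambda)y$ for the point at distance $(1-\lambda)\dist(x,y)$ from $x$ on the geodesic from $x$ to $y$. This point depends continuously on $(\lambda,x,y)$, and
\begin{equation}\label{eq:busemann}
\dist\big(\lambda x\oplus(1-\lambda)y,\ \lambda x'\oplus(1-\lambda)y'\big)\le\lambda\dist(x,x')+(1-\lambda)\dist(y,y').
\end{equation}
The space has covering dimension at most $d$ if every finite open cover has a finite open refinement in which each point lies in at most $d+1$ sets. Let $\mathcal N(h)$ be the least number of closed balls of radius $h$ that cover $\cG$.

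\begin{theorem}\label{thm:busemann}
Let $\cG$ have diameter at most $D$ and covering dimension at most $d$. Let $T:\cG\to\cG$ be $\gamma$-Lipschitz for a given $\gamma\ge1$, and let $\epsilon\in(0,D]$. Then $1+(d+1)\ln\mathcal N(\epsilon^2/(32D))$ queries suffice to find $x$ with $\dist(T(x),x)\le(1-1/\gamma)D+\epsilon$.
\end{theorem}
\begin{proof}
We first show that Lemma~\ref{lem:vote} holds in $\cG$. Otherwise the sets $U_y$ cover $\cG$. Choose an open refinement $V_i\subset U_{y_i}$, $i=1,\dots,N$, in which each point lies in at most $d+1$ sets. A subordinate partition of unity is a continuous map $\varphi$ from $\cG$ to the probability simplex in $\sR^N$.

Define maps from simplices to $\cG$ by $B_1\equiv y_1$ and
\[
B_j(p_1,\dots,p_j):=p_jy_j\oplus(1-p_j)B_{j-1}\Big(\frac{(p_1,\dots,p_{j-1})}{1-p_j}\Big),
\]
with value $y_j$ when $p_j=1$. They are continuous, including at $p_j=1$, because $\cG$ is bounded. By \eqref{eq:busemann} and induction, $\dist(B_N(p),w)\le\sum_ip_i\dist(y_i,w)$ for every $w$. Brouwer's theorem gives $p$ with $p=\varphi(x)$, where $x=B_N(p)$. At most $d+1$ of the $p_i$ are positive, and $x\in U_{y_i}$ for each of them. As before, some voter $w$ strictly prefers all these $y_i$ to $x$, which contradicts the last inequality.

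Now start Algorithm~\ref{alg:elim} with the centers of a smallest cover by balls of radius $h$. Apart from the bound on $|W_0|$, the proof of Proposition~\ref{prop:elim} uses only the triangle inequality. By \eqref{eq:busemann}, the proof of Theorem~\ref{thm:norm} then applies to $S(x):=\lambda x_0\oplus(1-\lambda)T(x)$.
\end{proof}

\subsection{Necessity of the Quadratic Dependence on the Dimension}

Call $T:\cC\to\cC$ a \emph{$\gamma$-quasi-contraction} if it is continuous and there is $z\in\cC$ with $\|T(x)-z\|\le\gamma\|x-z\|$ for all $x\in\cC$. On a unit ball and for $\gamma=1-\epsilon$, Proposition~\ref{prop:elim} finds an $\epsilon$-approximate fixed point of such an operator with $\cO(d^2\ln(1/\epsilon))$ queries. This is nearly optimal.

\begin{theorem}\label{thm:quasi}
Let $\cE=\{u\in\sR^{d+1}:\sum_iu_i=0\}$ with the $\ell_\infty$ norm, and let $\cC$ be its unit ball. Let $d$ be sufficiently large and $\epsilon\le d^{-4}$. Every deterministic algorithm that finds $\epsilon$-approximate fixed points of all $(1-\epsilon)$-quasi-contractions of $\cC$ makes $\Omega(d^2\ln(1/\epsilon)/\ln d)$ queries in the worst case.
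\end{theorem}
\begin{proof}
Let $n=d+1$, $k=\lfloor n/100\rfloor$, $\Delta=1/(10k)$, and $a_t=1-(t-1)\Delta$, so that $a_{k+1}=0.9$. Let $h_p=(\Delta/8)^p/16$ and $\delta_p=h_p\Delta/4$. An adversary plays one \emph{phase} for each $p\ge0$ with $\delta_p>n\epsilon$. Since $\delta_p\ge n^{-p-2}$, there are $\Omega(\ln(1/\epsilon)/\ln d)$ phases. A phase has $k$ \emph{stages} of $\lfloor n/2\rfloor$ queries each. Suppose the algorithm finishes within these phases. We count its output as a query, assume no query is repeated, and add dummy queries to complete the phases.

During phase $p$, the adversary chooses distinct indices $i_1,\dots,i_k$, one per stage, and then a set $R$ of $k$ further indices. These define
\[
q_p:=\sum_{t=1}^ka_te_{i_t}+0.9\sum_{i\in R}e_i,\qquad z:=\sum_ph_p(q_p-\mu\one),
\]
where $\mu:=(\sum_{t\le k}a_t+0.9k)/n\le0.02$. Thus $z\in\cE$ and $\|z\|\le1/8$.

\smallskip\noindent\textbf{The answers.}
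Consider a query $x$ in stage $t$ of phase $p$. If $\|x\|>1/2$, the answer is $y=0$. Otherwise the adversary computes
\[
u:=\frac1{h_p}\Big(x-\sum_{p'<p}h_{p'}(q_{p'}-\mu\one)\Big)+\mu\one-\sum_{s<t}a_se_{i_s},
\]
which satisfies $\sum_iu_i\le0.02n$. It \emph{marks} an index $j$ that maximizes $u_j$ outside $\{i_1,\dots,i_{t-1}\}$, and sets $I:=\{j\}\cup\{i:u_i>1/2\}$. If $I$ contained every index, then all $u_i$, including $u_j$, would exceed $1/2$, which is impossible. Let $\sigma_i=-1$ and $v_i=|I|/n-1$ for $i\in I$, and let $\sigma_i=1$ and $v_i=|I|/n$ otherwise. Then $v\in\cE$ and $1/n\le\sigma_iv_i\le1$. The answer is $y=x+\delta_pv$. In both cases, $y\in\cC$ and $\|y-x\|>\epsilon$.

At the end of stage $t$, the adversary lets $i_t$ be any index outside $\{i_1,\dots,i_{t-1}\}$ that was not marked in this stage. At the end of the phase, it chooses $R$ to meet the set $\Lambda:=\{i:u_i\le1/4\}$ of every query of the phase for which $|\Lambda|\ge n/5$. This is possible for large $n$: there are at most $n^2$ such sets, and a uniformly random $R$ misses each with probability at most $(5/6)^k$.

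\smallskip\noindent\textbf{Consistency.}
We claim that $\|y-z\|<(1-\epsilon)\|x-z\|$ for every query. This is clear if $\|x\|>1/2$. Otherwise $z-x=h_p(\zeta-u+\omega)$, where $\zeta:=q_p-\sum_{s<t}a_se_{i_s}\in[0,1]^n$, and the contribution $\omega$ of later phases satisfies $\|\omega\|\le\Delta/4$.

First, $\|\zeta-u\|\ge0.65$. If $|\Lambda|\ge n/5$, an index in $R\cap\Lambda$ shows this. If $|\Lambda|<n/5$, then $\sum_{i\in\Lambda}u_i\le0.02n-0.2n$, so some $u_i\le-0.9$. Next,
\[
-\sigma_i(\zeta_i-u_i)\le\|\zeta-u\|-\Delta\qquad\text{for all }i .
\]
For $i\ne j$, the left side is at most $1/2$. For $i=j$, we have $j\notin\{i_1,\dots,i_t\}$ and $u_j\ge u_{i_t}$, so $\zeta_j-u_j\le a_{t+1}-u_{i_t}=\zeta_{i_t}-u_{i_t}-\Delta$.

Taking $\omega$ into account, $-\sigma_i(z-x)_i\le\|z-x\|-2\delta_p$. Therefore $-\sigma_i(z-y)_i\le\|z-x\|-\delta_p$, while $\sigma_i(z-y)_i\le\|z-x\|-\delta_p/n$. The claim follows because $\delta_p/n>\epsilon$ and $\|z-x\|\le1$.

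Finally, for the query--answer pairs $(x^l,y^l)$, let $T(x):=z+\sum_l\varphi_l(x)(y^l-z)$. Here the $\varphi_l:\cC\to[0,1]$ are continuous, have disjoint supports, and satisfy $\varphi_l(x^l)=1$. If the supports are small enough, $T$ is a $(1-\epsilon)$-quasi-contraction of $\cC$. It agrees with all the answers, and no queried point has residual at most $\epsilon$.
\end{proof}

\section{Gradually Expansive Operators and the Nested Resolvent Algorithm}\label{sec:upper}

Theorem~\ref{thm:norm} does not solve gradually expansive problems directly, since their Lipschitz constant can be as large as $1+\alpha$. We instead apply elimination recursively, to resolvents. Our result is the following, and the rest of the section proves it.

\begin{theorem}\label{thm:upper}
For every $\alpha\in[0,1)$ there is a constant $K$ with the following property. Let $T$ be $\alpha$-gradually expansive in any norm, let $L\ge3$, and let $k$ be an integer with $1\le k\le L$. Then Algorithm~\ref{alg:nested} finds an $\epsilon$-approximate fixed point with at most $(D/\epsilon)^{1/k}(Kd^2L)^{k+2}$ queries. For $k=\lceil\sqrt{L/\ln(dL)}\rceil$, this is
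\[
\exp\Big(\cO\big(\sqrt{L\ln(dL)}+\ln(dL)\big)\Big).
\]
\end{theorem}

We rescale the norm so that $D=1$, and write $\beta:=1-\alpha$.

\subsection{Resolvents of Gradually Expansive Operators}

\begin{lemma}\label{lem:res}
For each $t>0$ and $x\in\cC$, there is a unique $y=J_t(x)\in\cC$ with $y+t(y-T(y))=x$. Moreover:
\begin{enumerate}
\item[(i)] $r(J_t(x))\le1/t$.
\item[(ii)] For all $x,x'\in\cC$,
\[
\big(1-\alpha\max\{\|x-J_t(x)\|,\|x'-J_t(x')\|\}\big)\,\|J_t(x)-J_t(x')\|\le\|x-x'\| .
\]
In particular, $J_t$ is $(1/\beta)$-Lipschitz.
\item[(iii)] For $M\ge1$, we have $J_t(x)=J_{t/M}\big(\frac1Mx+(1-\frac1M)J_t(x)\big)$ and $\|J_t(x)-J_{t/M}(x)\|\le(M-1)/\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:grad}, $T$ is 2-Lipschitz. Brouwer's theorem applied to $y\mapsto(x+tT(y))/(1+t)$ gives a solution. Every solution has $t\,r(y)=\|x-y\|\le1$, which is (i). If $y,y'$ are solutions for $x,x'$, then
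\[
\|x-x'\|\ge(1+t)\|y-y'\|-t\|T(y)-T(y')\|\ge\big(1-\alpha t\max\{r(y),r(y')\}\big)\|y-y'\| .
\]
This proves uniqueness and (ii). For $y=J_t(x)$ we have $y+\frac tM(y-T(y))=y+\frac1M(x-y)$, which is the identity in (iii). The point $y+\frac1M(x-y)$ is within $M-1$ of $x$, so the inequality in (iii) follows from (ii).
\end{proof}

By (iii), $J_t(x)$ is a fixed point of a map built from $J_{t/M}$. We will see that this map contracts toward $J_t(x)$ within a radius of order $1/M$. Given a warm start, elimination therefore multiplies $t$ by $M$ at a cost that is only logarithmic in $M$. The warm start is supplied by increasing $t$ slowly, and this is paid for only once, at the outermost level.

\subsection{The Algorithm and Its Analysis}

The parameters of Algorithm~\ref{alg:nested} are
\[
M:=(8/\epsilon)^{1/k},\qquad\gamma:=1-\frac{\beta}{2M},\qquad s_j:=\frac{\beta^2}{12M\cdot4^{j}},\qquad\bar\delta:=\min\Big\{\frac{s_k}2,\frac\epsilon6\Big\}.
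\]

\begin{algorithm}[ht]
\caption{Nested Resolvent Algorithm}\label{alg:nested}
\begin{algorithmic}[1]
\Function{Resolve}{$j,t,x,c,\delta$}
\If{$j=0$}
\State \Return the result of $\lceil\log_2(1/\delta)\rceil$ iterations of $y\mapsto\frac{x+tT(y)}{1+t}$, started at $c$
\EndIf
\State Let $S(y):=\textsc{Resolve}\big(j-1,\ t/M,\ \frac1Mx+(1-\frac1M)y,\ c,\ (1-\gamma)^2\delta/16\big)$
\State \Return $\textsc{Eliminate}\big(S,c,s_j,\gamma,(1-\gamma)\delta/2\big)$
\EndFunction
\Statex
\State Choose $x_0\in\cC$; \ $t\gets1/4$; \ $c\gets\textsc{Resolve}(0,t,x_0,x_0,\bar\delta)$
\While{$t<2/\epsilon$}
\State $t\gets\min\{2/\epsilon,\ (1+\beta s_k/2)t\}$
\State $c\gets\textsc{Resolve}(k,t,x_0,c,\bar\delta)$
\EndWhile
\State\Return $c$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:resolve}
Let $j\ge0$, $0<t\le M^j/4$, $\delta\in(0,1)$, and $x,c\in\cC$. If $j\ge1$, assume also that $\|c-J_t(x)\|\le s_j$. Then $\textsc{Resolve}(j,t,x,c,\delta)$ returns a point of $\cC$ within distance $\delta$ of $J_t(x)$.
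\end{lemma}
\begin{proof}
We use induction on $j$. For $j=0$, the iterated map has fixed point $J_t(x)$ and Lipschitz constant at most $2t/(1+t)<1/2$. The claim follows since $D=1$.

Let $j\ge1$. Write $z=J_t(x)$, $w(y)=\frac1Mx+(1-\frac1M)y$, and $S_0(y)=J_{t/M}(w(y))$. By Lemma~\ref{lem:res}(iii), $S_0(z)=z$, and so $\|w(z)-S_0(z)\|=\|x-z\|/M\le1/M$.

Take any $y\in\cC$ with $\|y-c\|\le2s_j$, so that $\|y-z\|\le3s_j$. Since $J_{t/M}$ is $(1/\beta)$-Lipschitz,
\[
\|w(y)-S_0(y)\|\le\frac1M+\Big(1+\frac1\beta\Big)3s_j\le\frac{1+\beta/2}{M}.
\]
We have $\alpha(1+\beta/2)\le1-\beta/2$, so Lemma~\ref{lem:res}(ii) yields
\[
\|S_0(y)-z\|\le\frac{1-1/M}{1-(1-\beta/2)/M}\,\|y-z\|\le\gamma\|y-z\| .
\]
In particular, $\|S_0(y)-c\|\le4s_j=s_{j-1}$. The induction hypothesis now shows that $S(y)\in\cC$ and $\|S(y)-S_0(y)\|\le(1-\gamma)^2\delta/16$. This is the value of $h$ in Proposition~\ref{prop:elim} for accuracy $(1-\gamma)\delta/2$. Hence \eqref{eq:quasi} holds, and the output is within $\delta$ of $z$.
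\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We claim that $\|c-J_t(x_0)\|\le\bar\delta$ after each assignment to $c$ in the main routine. This holds initially by Lemma~\ref{lem:resolve}. By Lemma~\ref{lem:res}(iii), an update of $t$ moves $J_t(x_0)$ by at most $s_k/2$, so the old $c$ is within $s_k$ of the new resolvent. As $t\le2/\epsilon=M^k/4$, Lemma~\ref{lem:resolve} restores the claim. The residual is 3-Lipschitz, so by Lemma~\ref{lem:res}(i) the output satisfies $r(c)\le\epsilon/2+3\bar\delta\le\epsilon$.

It remains to count queries; hidden constants depend only on $\alpha$. Every accuracy parameter passed to \textsc{Resolve} is at least $\delta_{\min}:=\bar\delta\,(\beta^2/(64M^2))^k$. Since $M^k=8/\epsilon$ and $k\le L$, we have $\ln(1/\delta_{\min})=\cO(L)$. By Proposition~\ref{prop:elim}, each call with $j\ge1$ makes at most
\[
B:=1+d(d+1)\ln(1+1/\delta_{\min})=\cO(d^2L)
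\]
recursive calls, and each call with $j=0$ makes at most $B$ queries to $T$. The main loop has at most $\lceil4\ln(8/\epsilon)/(\beta s_k)\rceil=\cO(4^kML)$ iterations. The total is $\cO(4^kML\,B^{k+1})$, and $M\le8\epsilon^{-1/k}$.
\end{proof}

\section{A Matching Lower Bound for Gradually Expansive Operators}\label{sec:lower}

We now show that the nesting in Algorithm~\ref{alg:nested} is unavoidable. In this section the norm is $\ell_\infty$, the domain is $\cC=[-\frac12,\frac12]^d$, and $D=1$.

\begin{theorem}\label{thm:lower}
Let $\alpha\in(0,1)$, and let $k\ge1$ and $b\ge2$ be integers. Set $m=\lceil14k\ln b\rceil$ and $n=kbm$. Suppose that $d\ge n$ and $\epsilon\le\alpha^kn^{-23k^2}$. For every randomized algorithm that makes at most $b^k-2$ queries, there is an $\alpha$-gradually expansive $T:\cC\to\cC$ on which it outputs an $\epsilon$-approximate fixed point with probability at most $1/4$.
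\end{theorem}

It suffices to treat $d=n$, because mapping any additional coordinates to zero preserves \eqref{eq:grad} and does not decrease residuals.

The hard operator has $k$ levels. Each level is a nonexpansive chain of $b$ blocks, whose hidden targets must be discovered in order. A level is frozen until all later levels are solved. The targets of those later levels change whenever the earlier ones move appreciably, so each level forces the next to be solved $b$ times. Freezing creates expansion, but only where a later level still has a residual, which \eqref{eq:grad} allows.

\subsection{Construction of the Hard Operators}

The targets come from random Lipschitz functions with a short range of dependence. We build these by a standard shifted-grid argument.

\begin{lemma}\label{lem:field}
For every $\rho>0$ there is a random 1-Lipschitz function $\xi:\sR^n\to\sR$, determined by independent uniform signs attached to open cubes of side $\rho$, with the following properties. For each $p$, the value $\xi(p)$ depends only on the signs of the cubes containing $p$. Moreover, with $a=\rho/(2(n+1)^2)$, each of the events $\xi(p)\ge a$ and $\xi(p)\le-a$ has probability at least $1/4$.
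\end{lemma}
\begin{proof}
Attach a sign $\sigma_Q$ to each open cell $Q$ of each of the grids $\rho(\mathbb Z^n+\frac{l}{n+1}\one)$, $l=0,\dots,n$, and set
\[
\xi(p):=\frac1{n+1}\sum_Q\sigma_Q\dist(p,\sR^n\setminus Q).
\]
The sum over one grid is 1-Lipschitz on each closed cell and vanishes on cell boundaries. It is therefore 1-Lipschitz on $\sR^n$, and so is $\xi$.

Each coordinate of $p$ is at distance less than $\rho/(2(n+1))$ from the hyperplanes of at most one grid. There are $n$ coordinates and $n+1$ grids, so some cell $Q$ has $\dist(p,\sR^n\setminus Q)\ge\rho/(2(n+1))$. Its sign enters $\xi(p)$ with coefficient at least $a$. The sum of the remaining terms is symmetric and independent of that sign, which proves the last claim.
\end{proof}

Split $x\in\sR^n$ into \emph{levels} $x_1,\dots,x_k$, and each level into \emph{blocks} $x_{i,1},\dots,x_{i,b}\in\sR^m$. Let $x_{<i}\in\sR^n$ be $x$ with levels $i,\dots,k$ set to zero, and let $x_{\le i}:=x_{<i+1}$. Define
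\[
\kappa:=\frac1{8b},\qquad\rho_i:=n^{-6i},\qquad A_i:=\frac{\kappa\rho_i}{2(n+1)^2},\qquad\tau_i:=\kappa A_i,\qquad\eta_i:=\Big(\frac{\alpha\tau_k^2}{8}\Big)^{k-i}.
\]
Since $n\ge10b\ge20$, we have $\rho_i/\tau_i=128b^2(n+1)^2\le2n^4$. In particular $\tau_k\ge n^{-11k}$, and
\begin{equation}\label{eq:params}
12b\rho_{i+1}<\tau_i<\rho_i,\qquad\epsilon\le(\alpha\tau_k^2/8)^k\le\eta_1\tau_k/2 .
\end{equation}

For each block $(i,c)$, define a random \emph{key} $g_{i,c}:\sR^n\to[-A_i,A_i]^m$. Each of its coordinates is $\med\{-A_i,\kappa\xi,A_i\}$, where $\med$ is the median and $\xi$ is an independent copy of the function from Lemma~\ref{lem:field} with $\rho=\rho_i$. The key is $\kappa$-Lipschitz. At any given point, each of its coordinates takes each of the values $\pm A_i$ with probability at least $1/4$. Set
\begin{align*}
E_{i,c}(x)&:=\|x_{i,c}-g_{i,c}(x_{<i})\|,\\
w_{i,c}(x)&:=(1-\kappa)\Big(A_i-\tau_i-\max_{c'<c}E_{i,c'}(x)\Big)_+,\\
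H_{i,c}(x)&:=\med\{-w_{i,c}(x),\ g_{i,c}(x_{<i}),\ w_{i,c}(x)\}\quad\text{(coordinatewise)},
\end{align*}
where an empty maximum is zero. The error $E_{i,c}$ is a $(1+\kappa)$-Lipschitz function of $x_{\le i}$. Hence $w_{i,c}$ and $H_i:=(H_{i,1},\dots,H_{i,b})$ are 1-Lipschitz. Finally, let $R_i(x):=\|H_i(x)-x_i\|$ and $\phi(t):=\med\{0,2-2t,1\}$, and define $T=(T_1,\dots,T_k)$ by
\begin{equation}\label{eq:hard}
T_i(x):=x_i+\eta_i\chi_i(x)\big(H_i(x)-x_i\big),\qquad\chi_i(x):=\min_{j>i}\phi\big(R_j(x)/\tau_j\big),\quad\chi_k\equiv1 .
\end{equation}

\begin{lemma}\label{lem:valid}
For every choice of the signs, $T$ maps $\cC$ to itself and is $\alpha$-gradually expansive. If $r(x)\le\epsilon$, then $R_j(x)\le\tau_j/2$ for all $j$.
\end{lemma}
\begin{proof}
Each $T_i(x)$ is a convex combination of $x_i$ and $H_i(x)$, so $T(\cC)\subset\cC$. We next observe that
\begin{equation}\label{eq:resid}
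R_j(x)>\tau_j/2\ \text{ for some }j\ge i\quad\Longrightarrow\quad r(x)>\eta_i\tau_k/2 .
\end{equation}
Indeed, the largest such $j$ has $\chi_j(x)=1$, so $r(x)\ge\eta_jR_j(x)$. Taking $i=1$ and using \eqref{eq:params} proves the last assertion.

For $x,y\in\cC$ and $\theta=\eta_i\chi_i(x)\in[0,1]$, we have
\[
T_i(x)-T_i(y)=(1-\theta)(x_i-y_i)+\theta\big(H_i(x)-H_i(y)\big)+\eta_i\big(\chi_i(x)-\chi_i(y)\big)\big(H_i(y)-y_i\big).
\]
The first two terms together have norm at most $\|x-y\|$. If the third is nonzero, then $i<k$ and $\chi_i<1$ at $x$ or at $y$. By \eqref{eq:resid}, $\max\{r(x),r(y)\}>\eta_{i+1}\tau_k/2$. The function $\chi_i$ is $(4/\tau_k)$-Lipschitz and $\|H_i(y)-y_i\|\le1$, so the third term has norm at most
\[
\frac{4\eta_i}{\tau_k}\|x-y\|=\frac{\alpha\eta_{i+1}\tau_k}{2}\|x-y\|\le\alpha\max\{r(x),r(y)\}\|x-y\| .\qedhere
\]
\end{proof}

\subsection{What a Query Reveals}

We say that $x$ \emph{opens} level $i$ if $R_j(x)<\tau_j$ for all $j>i$. This definition applies for $0\le i\le k$. Every point opens level $k$, and by Lemma~\ref{lem:valid} every $\epsilon$-approximate fixed point opens level $0$. We say that $x$ \emph{exposes} block $(i,c)$ if it opens level $i$ and $E_{i,c'}(x)<A_i-\tau_i$ for all $c'<c$.

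A sequence of queries is \emph{regular} if it has the following property for every block $(i,c)$:
\begin{quote}
whenever a query $x$ exposes $(i,c)$ and $E_{i,c}(x)<A_i$, some earlier query $x'$ exposes $(i,c)$ and satisfies $\|x'_{<i}-x_{<i}\|<\rho_i$.
\end{quote}
Informally, a regular sequence never guesses a key that it has not seen nearby.

\begin{lemma}\label{lem:regular}
If a deterministic algorithm makes at most $q$ queries to the random operator \eqref{eq:hard}, its query sequence is regular with probability at least $1-qkb(3/4)^m$.
\end{lemma}
\begin{proof}
If $x$ does not open level $i$, then $T_i(x)=x_i$. If it opens level $i$ but does not expose $(i,c)$, then $H_{i,c}(x)=0$. We can therefore evaluate $T(x)$ by visiting the levels in the order $k,\dots,1$ and their blocks in the order $1,\dots,b$, reading $g_{i,c}(x_{<i})$ only when $(i,c)$ is exposed. Whether a block is exposed is determined by the values read before it. Reading $g_{i,c}(x_{<i})$ means revealing the signs of this key on the cubes that contain $x_{<i}$.

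Suppose that $x$ exposes $(i,c)$ and that no earlier query $x'$ as in the definition exists. Two points of one open cube are at distance less than $\rho_i$, so none of the signs about to be read has been revealed. Conditionally on everything revealed so far, the $m$ coordinates of $g_{i,c}(x_{<i})$ are thus independent and have their original distribution. Each differs from the corresponding coordinate of $x_{i,c}$ by at least $A_i$ with probability at least $1/4$. Hence $E_{i,c}(x)<A_i$ has conditional probability at most $(3/4)^m$. A union bound over queries and blocks completes the proof.
\end{proof}

The next lemma gives the branching. Its second case handles algorithms that try to carry a solved level along a path instead of solving it afresh.

\begin{lemma}\label{lem:branch}
In a regular sequence, let $x$ be a query that opens level $i-1$, where $1\le i\le k$. Then there are queries $x^1,\dots,x^b$ that open level $i$ and satisfy
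\[
\|x^l_{<i}-x_{<i}\|<2b\rho_i\quad\text{for all }l,\qquad\|x^l_{\le i}-x^{l'}_{\le i}\|>\tau_i/2\quad\text{for }l\ne l' .
\]
\end{lemma}
\begin{proof}
We first check that $x$ exposes every block of level $i$. It opens level $i$ and has $R_i(x)<\tau_i$. Since $\|H_{i,c}(x)-g_{i,c}(x_{<i})\|\le A_i-w_{i,c}(x)$ and $\kappa A_i=\tau_i$,
\[
E_{i,c}(x)\le R_i(x)+A_i-w_{i,c}(x)\le3\tau_i+\max_{c'<c}E_{i,c'}(x).
\]
Thus every $E_{i,c}(x)$ is at most $3b\tau_i=3A_i/8<A_i-\tau_i$, as required.

Let $X$ be the set of queries $x'$ with $\|x'_{<i}-x_{<i}\|<2b\rho_i$.

\smallskip\noindent\textbf{Case 1: for every $c$, some $x^c\in X$ exposes $(i,c)$ and has $E_{i,c}(x^c)\ge A_i$.}
For $c<c'$, the query $x^{c'}$ exposes $(i,c')$, so $E_{i,c}(x^{c'})<A_i-\tau_i$. As $E_{i,c}$ is a 2-Lipschitz function of $x_{\le i}$, we get $\|x^c_{\le i}-x^{c'}_{\le i}\|>\tau_i/2$.

\smallskip\noindent\textbf{Case 2: for some $c$, every query in $X$ that exposes $(i,c)$ has $E_{i,c}<A_i$.}
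Start at $x$ and apply regularity repeatedly, for as long as the current query lies in $X$. This produces earlier and earlier queries that expose $(i,c)$, so it eventually leaves $X$. Along the way, the quantity $\|x'_{<i}-x_{<i}\|$ goes from $0$ to at least $2b\rho_i$, in steps smaller than $\rho_i$. It therefore visits each interval $[(2l-2)\rho_i,(2l-1)\rho_i)$, $l=1,\dots,b$. Take one query from each interval. Their projections onto the levels before $i$ are more than $\rho_i>\tau_i/2$ apart.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider a regular sequence. We claim that if a query $x$ opens level $i$, then at least $b^{k-i}$ queries $x'$ satisfy $\|x'_{\le i}-x_{\le i}\|\le3b\rho_{i+1}$.

For $i=k$, take $x'=x$. Assume the claim for $i$, and let $x$ open level $i-1$. Apply the claim to each of the queries $x^1,\dots,x^b$ from Lemma~\ref{lem:branch}. The resulting $b$ sets of queries are disjoint, because $6b\rho_{i+1}<\tau_i/2$ by \eqref{eq:params}. All their members satisfy $\|x'_{<i}-x_{<i}\|\le2b\rho_i+3b\rho_{i+1}\le3b\rho_i$. This is the claim for $i-1$.

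With $i=0$, we conclude that a regular sequence containing an $\epsilon$-approximate fixed point has at least $b^k$ queries. Now fix the random bits of the algorithm and count its output as one more query, for a total below $b^k$. The algorithm can succeed only if its sequence is not regular. By Lemma~\ref{lem:regular}, this has probability at most $b^k\cdot kb\cdot(3/4)^m\le b^{2k}b^{-4k}\le1/4$ over the signs. Averaging over the random bits, some choice of the signs makes the success probability at most $1/4$.
\end{proof}

\begin{corollary}\label{cor:tight}
Fix $\alpha\in(0,1)$. For all sufficiently large $L$ and all $d$ with $L^2\le d\le e^L$, the oracle complexity of finding $\epsilon$-approximate fixed points of $\alpha$-gradually expansive operators, in the worst case over $d$-dimensional normed spaces, is $\exp(\Theta(\sqrt{L\ln d}))$. This holds for both deterministic and randomized algorithms.
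\end{corollary}
\begin{proof}
In this range $\ln(dL)\le\frac32\ln d\le\frac32\sqrt{L\ln d}$, so Theorem~\ref{thm:upper} gives the upper bound.

For the lower bound, scale so that $D=1$, and let
\[
d_0:=\min\{d,e^{L/24}\},\qquad b:=\lfloor d_0^{1/3}\rfloor,\qquad k:=\big\lfloor\sqrt{L/(24\ln d_0)}\big\rfloor\ge1 .
\]
For large $L$ we have $d_0\ge L^2\ge1/\alpha$ and $m\le5k\ln d_0$. Hence $n\le5k^2d_0^{1/3}\ln d_0\le Ld_0^{1/3}\le d_0\le d$, and $\alpha^kn^{-23k^2}\ge d_0^{-24k^2}\ge\epsilon$. So Theorem~\ref{thm:lower} applies. Finally, $k\ln b=\Omega(\sqrt{L\ln d_0})$ and $\ln d_0\ge(\ln d)/24$.
\end{proof}

The square root has a simple explanation. The $k$ levels occupy geometrically decreasing scales, down to $\tau_k=n^{-\Theta(k)}$. To satisfy \eqref{eq:grad}, we make each level slower than the next by a factor polynomial in $\tau_k$. The construction thus uses $L\approx k^2\ln n$ digits of accuracy and forces $n^{\Omega(k)}$ queries.

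\section{Further Discussion and Open Problems}

\subsection{Running Time and Unknown Norms}

Our algorithms are efficient in queries only. Algorithm~\ref{alg:elim} maintains exponentially many voters, and its query points come from Brouwer's theorem. We do not know whether nonexpansive problems can be solved in time polynomial in $d$ and $L$ for a general norm given by an oracle. Unlike Halpern iteration, our algorithms also need to know the norm. Can a single algorithm, without this knowledge, achieve a polynomial query bound for all norms?

\subsection{The Dependence on the Dimension}

The operators in Theorem~\ref{thm:quasi} are quasi-contractions and need not be nonexpansive. It remains possible that $\cO(dL)$ queries suffice for nonexpansive operators in every norm. By that theorem, a deterministic algorithm achieving this would have to use more than contraction toward the fixed point.

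\subsection{Gradual Expansion in Euclidean Spaces}

Our lower bound uses the $\ell_\infty$ norm in an essential way, since there one level can track a Lipschitz function of the others without creating expansion. Theorem~\ref{thm:upper} applies to the Euclidean norm but may not be tight for it. Determining the complexity in that case would be of interest for the root-finding and weakly convex problems considered in \cite{Dia25}.

\end{document}
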